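\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\G}{\Gamma}
\newcommand{\Tad}{T_{\mathrm{ad}}}
\newcommand{\ext}{{\textstyle\bigwedge}}
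\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}

\title{Spherical Varieties of Loop Groups and Kac--Moody Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fg$ be a symmetrizable Kac--Moody algebra. We call a commutative domain with a $\fg$-action spherical if it is a multiplicity free sum of integrable highest weight modules and satisfies a normality and a finiteness condition. We classify spherical algebras, extending the classification of affine spherical varieties. The existence part of Luna's conjecture remains true. The uniqueness part fails, and we determine the moduli. As an application, we attach to every quasi-Hamiltonian model space of a simple group a smooth projective spherical variety of the loop group with the same local models.
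\end{abstract}

\maketitle

\section{Introduction}

A normal affine variety with an action of a connected reductive group is \emph{spherical} if no irreducible representation occurs twice in its coordinate ring. Spherical varieties are classified by combinatorial data. The classification was conjectured by D.~Luna \cite{Lu2}; uniqueness was proved by I.~Losev \cite{Lo1,Lo2} and existence by P.~Bravi and G.~Pezzini \cite{BP}. A different approach is due to S.~Cupit-Foutou \cite{CF}. The symplectic counterpart is F.~Knop's classification of multiplicity free Hamiltonian manifolds \cite{Kn2}.

On the symplectic side, the theory has been carried over to loop groups. Their Hamiltonian actions are encoded by the quasi-Hamiltonian manifolds of \cite{AMM}, and Knop classified the multiplicity free ones in \cite{Kn3}. K.~Paulus and B.~Van Steirteghem \cite{PV} then listed the \emph{quasi-Hamiltonian model spaces}, which are the analogues of varieties whose coordinate ring contains each irreducible representation once. The spherical varieties in these papers are finite-dimensional local models. The objects for which the manifolds stand in, the spherical varieties of the loop group itself, have not been classified.

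The closest earlier work is Pezzini's \cite{Pe}. He studied subgroups $H$ of a parabolic subgroup $\mathcal P$ of a Kac--Moody group such that $\mathcal P/H$ is finite-dimensional and spherical under a finite-dimensional Levi subgroup, and he proved that their invariants satisfy Luna's axioms. An analogue of the wonderful compactification for loop groups was constructed by P.~Solis \cite{So}.

Our main result, Theorem~\ref{main}, is a classification for every symmetrizable Kac--Moody algebra. We work with coordinate rings, and we do not assume that they are induced from a parabolic subgroup. Every datum allowed by Luna's axioms turns out to be realized, but in general by a continuous family. The parameters come from linear relations between spherical roots and from invariant quadratic forms on a nilradical. Corollary~\ref{loop} spells this out for loop groups. Corollary~\ref{model} gives algebraic counterparts of all the model spaces of \cite{PV}.

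The statements are in Section~\ref{s2}. The proof follows the strategy that Cupit-Foutou \cite{CF} used for reductive groups: pass to the Cox ring \cite{Br} and show that the multiplication of its horospherical degeneration deforms without obstruction, in the sense of \cite{AB}. Our proof of unobstructedness, in Section~\ref{s4}, is different from hers. We localize one weight at a time, as K.~Altmann \cite{Al} does for toric singularities, and we treat the weights which this leaves with a vanishing theorem of Akizuki--Nakano type, proved in Section~\ref{s3}. Section~\ref{s5} constructs Cox rings and completes the proof. Section~\ref{s6} contains the applications.

\subsection*{Notation}
Throughout, $\fg=\fn^-\oplus\ft\oplus\fn$ is a complex symmetrizable Kac--Moody algebra \cite{Ka}, possibly with an extra central summand. It has simple roots $S$, Chevalley generators $e_\al,f_\al$, and a nondegenerate invariant form with $(\al,\al)>0$ for $\al\in S$. We fix a weight lattice $P\subset\ft^*$ containing $S$ and fundamental weights $\varpi_\al$. For $\lambda$ in the set $P_+$ of dominant weights, $V(\lambda)$ is the simple module with highest weight vector $v_\lambda$. For $J\subset S$ we have the parabolic decomposition $\fg=\fu_J^-\oplus\fl_J\oplus\fu_J$ and the simple $\fl_J$-modules $V_J(\lambda)$; we write $\C_\lambda$ for the one-dimensional ones. If $J$ is of finite type, $L_J$ is the reductive group with Lie algebra $\fl_J$ and weight lattice $P$. For $X\subset P$, the set of simple roots orthogonal to $X$ is $X^\perp$. We put $\Tad=\Hom(\Z S,\C^\times)$.

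\section{Prerequisites and main result}\label{s2}

\begin{defn}
A \textbf{spherical algebra} is a commutative domain $R$ on which $\fg$ acts by derivations, such that $R\cong\bigoplus_{\lambda\in\G}V(\lambda)$, where the \textbf{weight monoid} $\G\subset P_+$ is finitely generated, $\G=\Z\G\cap\R_{\ge0}\G$, and $\G^\perp$ is of finite type. The \textbf{root monoid} of $R$ is generated by the $\nu\in\N S$ such that $V(\lambda+\mu-\nu)\subset V(\lambda)V(\mu)$ for some $\lambda,\mu\in\G$.
\end{defn}

If $\dim\fg<\infty$, these are the coordinate rings of affine spherical varieties. If $\fg$ is affine, the condition on $\G^\perp$ only says that $[\fg,\fg]$ acts nontrivially. The next definition arranges Luna's axioms in a way that suits us.

\begin{defn}
A \textbf{divisor datum} consists of a subgroup $\Lambda\subset P$, a finite set $\Delta$, elements $\rho_D\in\Lambda^*=\Hom(\Lambda,\Z)$ for $D\in\Delta$, and subsets $\Delta(\al)\subset\Delta$ for $\al\in S$, subject to the following conditions, in which coroots are restricted to $\Lambda$.
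\begin{enumerate}[label=(D\arabic*)]
\item Every $\al\in S$ is of one of four types:
\begin{itemize}
\item[(p)] $\Delta(\al)=\emptyset$ and $\al^\vee=0$;
\item[(b)] $\Delta(\al)=\{D\}$ and $\al^\vee=\rho_D$;
\item[(2a)] $\Delta(\al)=\{D\}$, $\al^\vee=2\rho_D$, $2\al\in\Lambda$ and $\al\notin\Lambda$;
\item[(a)] $\Delta(\al)=\{D,D'\}$ with $D\ne D'$, $\al^\vee=\rho_D+\rho_{D'}$, $\al\in\Lambda$ and $\rho_D(\al)=\rho_{D'}(\al)=1$.
\end{itemize}
The set $I$ of roots of type (p) is of finite type.
\item If $\al\ne\beta$ are of type (b) and $\Delta(\al)=\Delta(\beta)$, then $\al\perp\beta$ and $\al+\beta\in\Lambda$.
\item Let $\Sigma_0$ consist of the roots of type (a), the doubles of the roots of type (2a), and the sums $\al+\beta$ in (D2). If $\sigma\in\Sigma_0$, then $\rho_D(\sigma)\le0$ for all $D$ outside $\Delta(\sigma):=\bigcup_{\al\in\supp\sigma}\Delta(\al)$.
\end{enumerate}
The elements of $\Delta(\al)$ are the \textbf{colors} of $\al$. The weight monoid of the datum is $\G=\{\lambda\in\Lambda:\rho_D(\lambda)\ge0\text{ for all }D\}$. The datum is \textbf{affine} if $\Z\G=\Lambda$, no $\rho_D$ is zero, and $\rho$ maps the non-colors bijectively to the primitive generators of those extremal rays of the dual cone of $\G$ which contain no color. It is \textbf{free} if the family $(\rho_D)_{D\in\Delta}$ is part of a basis of $\Lambda^*$.
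\end{defn}

Free data are affine. We put $a_{D\al}=0$ if $D\notin\Delta(\al)$; otherwise $a_{D\al}=2$ in type (2a) and $a_{D\al}=1$ in types (a) and (b). Thus $\al^\vee=\sum_Da_{D\al}\rho_D$. A color of a root of type (a) or (2a) is positive on that root, so it is not a positive multiple of another simple coroot. It follows that roots which share a color are either all of type (a), or form a pair as in (D2).

\begin{defn}\label{params}
Fix a divisor datum and put $\fl=\fl_I$, $\fu=\fu_I$.
\begin{enumerate}[(a)]
\item $\Sigma_1$ is the set of $\sigma\in\Lambda$ which occur in Table~\ref{tab}, with $\supp\sigma\setminus I$ as indicated, and such that every $D$ with $\rho_D(\sigma)>0$ is the only color of some simple root.
\item For $\nu\in\N S\cap\Lambda$, we let $\cQ_\nu=\Hom_{\fl\oplus\fu}(\Sym^2\fu,\C_\nu)$ be the finite-dimensional space of invariant quadratic forms of weight $\nu$ on $\fu$.
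\end{enumerate}
\end{defn}

\begin{table}[ht]
\caption{Spherical roots, in Bourbaki's numbering. In the last two rows the support is required not to be of finite type.}\label{tab}
\small
\begin{tabular}{l|l|l}
$\supp\sigma$&$\sigma$&$\supp\sigma\setminus I$\\ \hline
$\mathsf A_r$ or $\mathsf B_r$, $r\ge2$&$\al_1+\dots+\al_r$&$\{\al_1,\al_r\}$\\
$\mathsf B_r$, $r\ge2$&$2\al_1+\dots+2\al_r$&$\{\al_1\}$\\
$\mathsf B_3$&$\al_1+2\al_2+3\al_3$&$\{\al_3\}$\\
$\mathsf C_r$, $r\ge3$&$\al_1+2\al_2+\dots+2\al_{r-1}+\al_r$&$\{\al_2\}$ or $\{\al_1,\al_2\}$\\
$\mathsf D_r$, $r\ge3$&$2\al_1+\dots+2\al_{r-2}+\al_{r-1}+\al_r$&$\{\al_1\}$\\
$\mathsf F_4$&$\al_1+2\al_2+3\al_3+2\al_4$&$\{\al_4\}$\\
$\mathsf G_2$&$\al_1+\al_2$&$\{\al_1,\al_2\}$\\
$\mathsf G_2$&$4\al_1+2\al_2$&$\{\al_1\}$\\ \hline
$\mathsf A_r\cup\{\beta\}$, $r\ge1$, $\la\beta,\al_j^\vee\ra=-\delta_{jr}$&$\al_1+\dots+\al_r+\beta$&$\{\al_1,\beta\}$\\
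$\mathsf C_r\cup\{\beta\}$, $r\ge2$, $\la\beta,\al_j^\vee\ra=-\delta_{j1}$&$\beta+2\al_1+\dots+2\al_{r-1}+\al_r$&$\{\al_1,\beta\}$
\end{tabular}
\end{table}

In Section~\ref{s5} we attach to each spherical algebra a divisor datum, made of its Borel-stable prime divisors, and a Cox ring. A \textbf{marking} of the algebra by a given datum is an identification of the two data. It is unique if it exists, unless $\rho_D=\rho_{D'}$ for the two colors of some root of type (a).

\begin{thm}\label{main}
Let $\fg$ be a symmetrizable Kac--Moody algebra.
\begin{enumerate}[(a)]
\item The datum of a spherical algebra $R$ is an affine divisor datum with the same weight monoid as $R$.
\item For every affine divisor datum, the isomorphism classes of spherical algebras marked by it are in bijection with the $\Tad$-orbits on
\[
(\C^\times)^{\Sigma_0}\times\C^{\Sigma_1}\times\prod_{0\ne\nu\in\N S\cap(-\G)}\cQ_\nu .
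\]
Here $\Tad$ acts on each factor by the character which indexes it.
\item The root monoid of the Cox ring of the algebra with coordinates $(t_\nu)$ is generated by the $\nu$ with $t_\nu\ne0$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(a),wide]
\item If $\dim\fg<\infty$, the product is empty and the theorem is a form of the known classification of affine spherical varieties. The proof does not use that classification.
\item In particular, every set $\Sigma$ with $\Sigma_0\subset\Sigma\subset\Sigma_0\cup\Sigma_1$ generates the root monoid of some Cox ring. This is the existence statement of Luna's conjecture. It also covers data which are not affine, such as those of wonderful varieties, because every datum has a free extension with the same $\Sigma_0$ and $\Sigma_1$; see \eqref{free}.
\item For affine $\fg$, the last two rows of Table~\ref{tab} give only the sum of the simple roots in type $\mathsf G_2^{(1)}$, and the null root minus the shortest simple root in type $\mathsf A_{2n}^{(2)}$.
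\end{enumerate}
\end{rem}

Now let $\fg$ be affine of type $\mathsf X_n^{(r)}$, with null root $\delta$ and loop coordinate $z$. If $\pm\delta\in\G$, then $q=v_{-\delta}$ is a unit, and $R/(q-1)$ is a multiplicity free algebra for the centrally extended loop algebra $[\fg,\fg]$. Such algebras can be twisted by \emph{coordinate changes} $z\mapsto z+c_1z^{r+1}+c_2z^{2r+1}+\cdots$; see Section~\ref{s6}.

\begin{cor}\label{loop}
Let $\fg$ be affine and fix an affine divisor datum with $\pm\delta\in\G$. Let $\Sigma_2$ be the set of $k\delta$ with $k>0$, $r\nmid k$ and $\cQ_{k\delta}\ne0$. It is empty unless $r>1$ and $I$ contains all long simple roots. Up to isomorphism and coordinate change, the spherical algebras marked by the datum are in bijection with the $\Tad$-orbits on $(\C^\times)^{\Sigma_0}\times\C^{\Sigma_1\cup\Sigma_2}$.
\end{cor}

Finally, let $K$ be a simple and simply connected compact Lie group with an automorphism $\tau$. We use the affine root system $\Phi_\tau$, its weight lattice $\Lambda_\tau$ and its alcove $\mathcal A$ as in \cite[\S2]{PV}. A model $K\tau$-space $M$ is determined by a lattice $\Lambda_M\subset\Lambda_\tau$. Its \emph{local model} $Z_i$ at the vertex $\mathsf v_i$ of $\mathcal A$ is the smooth affine spherical variety with weight monoid $\Lambda_M\cap\R_{\ge0}(\mathcal A-\mathsf v_i)$. Let $\fg$ have the Cartan matrix of $\Phi_\tau$, and let $P=\Z\delta\oplus\bigoplus_\al\Z\varpi_\al$. The weights of level zero modulo $\delta$ form the lattice $\Lambda_\tau$. Choose a subgroup $\Lambda\subset P$ of finite index whose level zero part is the preimage of $\Lambda_M$, such that each simple coroot which is even on $\Lambda_M$ is even on $\Lambda$. For instance, adjoin $2\varpi_{\al_0}$ to that preimage.

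\begin{cor}\label{model}
For every model $K\tau$-space $M$ there is a spherical algebra $R$ with weight monoid $\Lambda\cap P_+$ such that $\Proj R/(q-1)$, for the grading by level, is covered by loop group translates of open subsets isomorphic to $\mathbb A^\infty\times Z_i$.
\end{cor}

Here $\mathbb A^\infty=\Spec\C[x_1,x_2,\dots]$, and it is in this sense that the scheme is smooth. We do not construct an analytic isomorphism with the Hamiltonian loop group space of $M$.

\section{Local structure and a vanishing theorem}\label{s3}

For a spherical algebra $R$ and $J\subset S$ of finite type, put $R_J=R^{\fu_J}=\bigoplus_{\lambda\in\G}V_J(\lambda)$. Its highest weight vectors span $\C[\G]$, so it is the coordinate ring of an affine spherical $L_J$-variety. We first adapt the local structure theorem of \cite{BLV}.

\begin{lem}\label{lst}
Let $\lambda\in\G$ be such that $J=\lambda^\perp$ is of finite type, and put $p=v_\lambda$. Then $R[p^{-1}]\cong R_J[p^{-1}]\otimes\Sym\fu_J^-$, where $y\in\fu_J^-$ corresponds to $yp/p$.
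\end{lem}

\begin{proof}
Grade $\fg=\bigoplus\fg_k$ by the number of simple roots outside $J$. For $k\ge0$ let $A_k\subset R[p^{-1}]$ be the subalgebra killed by all $\fg_j$ with $j>k$. Then $A_0=R_J[p^{-1}]$ and $\bigcup A_k=R[p^{-1}]$. For $k>0$, the space $\fg_k$ acts on $A_k$ by commuting locally nilpotent derivations. If $x\in\fg_k$ and $y\in\fg_{-k}$, then $yp/p\in A_k$ and $x(yp/p)=\lambda([x,y])$. This pairing is perfect, since $(\lambda,\gamma)>0$ for the roots $\gamma$ of $\fu_J$. By Taylor's formula, $A_k=A_{k-1}\otimes\Sym\fg_{-k}$.
\end{proof}

Let $I$ be of finite type, $\fl=\fl_I$ and $\fu=\fu_I$. Let $\chi$ be $2\sum_\al\varpi_\al$ minus the sum of the positive roots of $\fl$. Then $\chi\perp I$. For $\al\notin I$ we have $\la\chi,\al^\vee\ra\ge2$, with equality exactly when $\al\perp I$. The next result is an algebraic form of the Akizuki--Nakano theorem. Nakano's identity was used in the cohomology of loop algebras by C.~Teleman \cite{Te}.

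\begin{prop}\label{nakano}
Let $\nu\in\N S$ be orthogonal to $I$, and assume
\begin{equation}\label{ample}
\la\nu,\al^\vee\ra<\la\chi,\al^\vee\ra\quad\text{for all }\al\in S\setminus I.
\end{equation}
Then the $\fl$-module $\C_\nu$ does not occur in $H_j(\fu,\ext^i\fu)$ for $j>i$.
\end{prop}

\begin{proof}
Give $\fu$ its standard positive definite Hermitian form. Let $\gamma:\fu\to\fu\otimes\fu$ be the adjoint of the bracket $\mathrm{br}$. Let $(l_s)$, $(l^s)$ be dual bases of $\fl$, and let $h_\mu\in\ft$ be dual to $\mu\in\ft^*$. Kostant's formula, in the form \cite[Theorem~3.4.2]{Ku}, says that the Laplacian of $\ext\fu$ is $\frac12(h_\chi-\sum l_sl^s)$. In degrees one and two this reads
\begin{equation}\label{kostant}
\begin{aligned}
\mathrm{br}(\gamma x)&=\Bigl(h_\chi-\sum l_sl^s\Bigr)x,\\
\gamma[x,y]-x\cdot\gamma y+y\cdot\gamma x&=-\sum(l_s\otimes l^s)(x\otimes y-y\otimes x).
\end{aligned}
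\end{equation}

Let $E=\ext(\fu\oplus\fu)$, write $x_1,x_2$ for the two copies of $x\in\fu$, and put $(x\otimes y)_{kl}=x_k\wedge y_l$. Let $\partial_1$ be the Chevalley--Eilenberg boundary, with $\partial_1(u\wedge v)=[u,v]$, for the bracket
\[
[x_1,y_1]=[x,y]_1,\qquad[x_1,y_2]=[x,y]_2,\qquad[x_2,y_2]=0 .
\]
Define $\partial_2$ by exchanging the indices. Its homology in bidegree $(i,j)$ is $H_j(\fu,\ext^i\fu)$. Its adjoint $d$ is the odd derivation with $dx_1=(\gamma x)_{21}$ and $dx_2=\frac12(\gamma x)_{22}$. For $l\in\fl$, let $N(l)$ be the derivation with $x_1\mapsto[l,x]_2$ and $x_2\mapsto0$. We claim that
\begin{equation}\label{curv}
\partial_1d+d\partial_1=N(h_\chi)-\sum N(l_s)\,l^s .
\end{equation}
Both sides are differential operators of order at most two which kill $1$. They agree in degree one by the first formula in \eqref{kostant}. On $u\wedge v$, the left side differs from a derivation by $d[u,v]-u\cdot dv+v\cdot du$. Let $\Xi$ be the left side of the second formula in \eqref{kostant}. For $(u,v)=(x_1,y_1)$, $(x_1,y_2)$, $(x_2,y_2)$ this difference is $\Xi_{21}$, $\frac12\Xi_{22}$, $0$, respectively. By \eqref{kostant} it equals $-\sum(N(l_s)u\wedge l^sv+l^su\wedge N(l_s)v)$ in each case, which proves \eqref{curv}.

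On the finite-dimensional $\C_\nu$-isotypic part of $E$, the right side of \eqref{curv} is $N:=N(h)$ with $h=h_{\chi-\nu}$. The element $h$ is central in $\fl$, and by \eqref{ample} its eigenvalues on $\fu$ are positive. Let $x,y\in\fu$ denote eigenvectors with eigenvalues $a,b$. Identify $\fu\oplus\fu$ with $\fu\otimes\C^2$ by $x\otimes\epsilon_1=x_1$ and $x\otimes\epsilon_2=ax_2$, and use the new Hermitian form $\|x\otimes s\|^2=a|x|^2|s|^2$. Then $\mathrm U(2)$ acts unitarily on $E$, commuting with $\fl$, and $N$ is the element $\epsilon_1\mapsto\epsilon_2$ of $\mathfrak{gl}_2$. For a linear form $\ell$ on $\C^2$, let $D_\ell$ be the boundary operator formed with the skew map
\[
[x\otimes s,y\otimes t]=[x,y]\otimes\frac{b\,\ell(s)\,t+a\,\ell(t)\,s}{a+b}.
\]
For the coordinate forms we find $D_1=\partial_1$ and $D_2=G^{-1}\partial_2G$, where $G$ is the automorphism $x_1\mapsto ax_1$, $x_2\mapsto a^{-1}x_2$ of $E$. Thus $D_2$ is the adjoint of $d$ for the new form, and \eqref{curv} becomes $D_1D_2^*+D_2^*D_1=N$.

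The map $\ell\mapsto D_\ell$ is linear and $\mathrm{GL}_2$-equivariant. Hence $[N^*,D_1]=-D_2$ and $[N^*,D_2^*]=D_1^*$. Moreover $[N^*,N]=i-j$ in bidegree $(i,j)$. Taking the commutator with $N^*$ gives
\[
D_2D_2^*+D_2^*D_2=D_1D_1^*+D_1^*D_1+(j-i).
\]
For $j>i$ this operator is positive definite, so the homology of $D_2$ vanishes.
\end{proof}

By the Chevalley involution, the same holds for $\fu^-$ and $\C_{-\nu}$.

\section{Multiplication laws}\label{s4}

\emph{In this section we fix a free divisor datum}, and weights $\omega_D\in\Lambda$ with $\rho_{D'}(\omega_D)=\delta_{DD'}$. Let $R=\bigoplus_{\lambda\in\G}V(\lambda)$ with the Cartan product $m_0$, for which $v_\lambda v_\mu=v_{\lambda+\mu}$. It is a domain, graded by $\Lambda$.

A \textbf{law} is a commutative, associative, $\fg$-equivariant product $m=m_0+\sum m_\nu$ on $R$, where $0\ne\nu\in\N S\cap\Lambda$ and $m_\nu$ has degree $-\nu$. There is no convergence problem, since a vector of $V(\lambda)\otimes V(\mu)$ lies in finitely many isotypic components. Every law defines a spherical algebra. Every spherical algebra with weight monoid $\G$ arises in this way, as its $\fn$-invariants are isomorphic to $\C[\G]$. Isomorphisms between laws are given by characters of $\Lambda$, so isomorphism classes are $\Tad$-orbits, as in \cite{AB}.

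For a commutative algebra $A$, let $\mathcal H_i(A)$ be $A^{\otimes(i+1)}$ modulo shuffle products. The Harrison complex $A\otimes\mathcal H_\bullet(A)$ represents the cotangent complex of $A$, and $\Hom(\mathcal H_\bullet(A),A)$ computes the cotangent cohomology $T^\bullet(A)$; see \cite[Chapter~4]{Lod}. Let $T^i_\nu$ be the cohomology of the complex $\Hom_\fg(\mathcal H_\bullet(R),R)_{-\nu}$ of equivariant cochains of degree $-\nu$. For $\nu\ne0$ it has no cochains with $i=0$, so $T^1_\nu$ is a space of cocycles.

\begin{thm}\label{unobs}
Let $0\ne\nu\in\N S\cap\Lambda$. Then $T^2_\nu=0$. Moreover $T^1_\nu\cong\C$ if $\nu\in\Sigma_0\cup\Sigma_1$, $T^1_\nu\cong\cQ_\nu$ if $-\nu\in\G$, and $T^1_\nu=0$ otherwise.
\end{thm}

Fix $\nu$, and put
\[
\Delta^+=\{D:\rho_D(\nu)>0\},\qquad|\nu|=\sum_{D\in\Delta^+}\rho_D(\nu).
\]
For $F\subset\Delta^+$ let $J=J_F=\{\al:\Delta(\al)\subset F\}$. This set contains $I$ and is of finite type. Indeed, let $\eta\in\N J$ be the part of $\nu$ supported in $J$. Then $\la\eta,\al^\vee\ra\ge\la\nu,\al^\vee\ra\ge0$ for $\al\in J$, and the last inequality is strict for $\al\notin I$. By \cite[Theorem~4.3]{Ka}, every component of $J$ which is not contained in $I$ is of finite type.

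Let $\G_F=\{\lambda\in\Lambda:\rho_D(\lambda)\ge0\text{ for }D\in F\}$, with group of units $\G_F^\times$, and consider the Cartan rings
\[
B=B_F=\bigoplus_{\lambda\in\G_F}V_J(\lambda)=C\otimes\C[\G_F^\times],\qquad C=\bigoplus_{(k_D)\in\N^F}V_J\Bigl(\sum k_D\omega_D\Bigr).
\]
The projections $V(\lambda)\to V_J(\lambda)$ form an algebra homomorphism $\pi:R\to B$. It is equivariant for $\fl_J\oplus\fu_J^-$, with $\fu_J^-$ acting trivially on $B$. So we have a double complex
\[
K_F^{i,j}=\Hom_{\fl_J}\bigl(\ext^j\fu_J^-\otimes\mathcal H_i(R),B\bigr)_{-\nu},
\]
with the Harrison and the Chevalley--Eilenberg differentials. Composition with the projections gives maps $T^n_\nu\to H^n(K_F)\to H^n(K_\emptyset)$.

\begin{lem}\label{localize}
\begin{enumerate}[(a)]
\item $T^n_\nu\cong H^n(K_{\Delta^+})$.
\item Suppose that every $D\in\Delta^+$ is the only color of some simple root, and that $\nu$ is not a multiple of a simple root. Then $T^2_\nu\to H^2(K_F)$ is injective for all $F\subset\Delta^+$.
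\item If $F\ne\emptyset$, then $H^n(K_F)\cong\bigoplus_{i+j=n}\Hom_{\fl_J}\bigl(H_j(\fu_J^-),T^i(B)_{-\nu}\bigr)$.
\item If \eqref{ample} holds, then $H^n(K_\emptyset)\cong\Hom_\fl\bigl(H_n(\fu^-,\fu^-),\C_{-\nu}\bigr)$. In particular $H^2(K_\emptyset)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{GL}, $H_j(\fu_J^-,V(\mu))$ is the sum of the $V_J(w\cdot\mu)$, where $w$ runs over the Weyl group elements of length $j$ for which the dot translate $w\cdot\mu$ is $J$-dominant. This weight is dominant only for $w=1$. For (a) and (b) we take Lie algebra cohomology first.

(a) If $\lambda\in\G$ and $\lambda-\nu\in\G_{\Delta^+}$, then $\lambda-\nu\in\G$, because $\rho_D(\nu)\le0$ for $D\notin\Delta^+$. So all cochains take values in summands of $B$ with dominant highest weight. Only $j=0$ contributes, and it gives the complex which defines $T^n_\nu$.

(b) It is enough to treat $F=\emptyset$. If $\lambda\in\G$ and $\lambda-\nu$ is dominant, then $\lambda-\nu\in\G$ by the hypothesis on $\Delta^+$. So again $E_2^{n,0}=T^n_\nu$. The kernel of the edge map $E_2^{2,0}\to H^2(K_\emptyset)$ is a subquotient of $E_1^{0,1}=\prod_\lambda\Hom_\fl(H_1(\fu^-,V(\lambda)),\C_{\lambda-\nu})$. This space is zero, since $\lambda-s_\al\cdot\lambda\in\N\al$.

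For (c) and (d) we take Harrison cohomology first. Apply Lemma~\ref{lst} to $\lambda=\sum_{D\notin F}\omega_D$. It gives $R[p^{-1}]=B\otimes\Sym\fu_J^-$, where the variables have degree zero and generate the kernel $\mathcal I$ of $\pi$.

(c) The cone of $B\otimes\mathcal H_\bullet(R)\to B\otimes\mathcal H_\bullet(B)$ is the cotangent complex of $\pi$. Its only homology is $\mathcal I/\mathcal I^2\cong B\otimes\fu_J^-$. This module and the terms of the cone are projective in the category of graded $L_J$-equivariant $B$-modules, so the cone is homotopy equivalent to its homology. There are no nonzero maps of degree $-\nu$ from $\ext^j\fu_J^-\otimes\fu_J^-$ to $B$, because $-\nu\notin\G_F$. Hence we may replace $\mathcal H_i(R)$ by $\mathcal H_i(B)$ in $K_F$. Now $\fu_J^-$ acts trivially on the coefficients, and the K\"unneth formula applies.

(d) Here $B=\C[\Lambda]$, and $R[p^{-1}]$ is a polynomial ring over it. Hence $B\otimes\mathcal H_\bullet(R)$ is homotopy equivalent to $B\otimes_R\Omega_R$. Let $\Omega$ be the degree zero part of this module. Then $H^n(K_\emptyset)=\Hom_\fl(H_n(\fu^-,\Omega),\C_{-\nu})$. The pairing $(g,y)\mapsto\pi(yg)$ between $(\mathcal I/\mathcal I^2)_0$ and $\fg/(\fl\oplus\fu^-)$ is invariant under $\fl\oplus\fu^-$, and it is perfect by the proof of Lemma~\ref{lst}. So there is an exact sequence
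\begin{equation}\label{cot}
0\to\fu^-\to\Omega\to\Lambda\otimes\C\to0,
\end{equation}
whose last term is a trivial module. Now apply Proposition~\ref{nakano} with $i=0$ and $i=1$.
\end{proof}

\begin{lem}\label{koszul}
Grade $C$ by $\sum k_D$. Then $T^i(C)$ vanishes in degrees below $-(i+1)$, and $T^2(C)$ also vanishes in degree $-3$.
\end{lem}

\begin{proof}
The ring $C$ is the ring of sections of a family of semi-ample line bundles on a finite-dimensional flag variety, so it is Koszul \cite[Theorem~3.5.3]{BK}. Equivalently, it has a free differential graded resolution $Q[X_1,X_2,\dots]$, with $Q=\Sym C_1$, in which the variables $X_i$ have homological degree $i$ and internal degree $i+1$. This gives the first claim.

For the second we use an argument going back to Gulliksen; cf.\ \cite{GuL}. A nonzero class of degree $-3$ in $T^2(C)$ lifts to a homogeneous $Q$-linear derivation $\theta$ of the resolution which commutes with the differential and sends some $y$ in the span of $X_2$ to $1$. It descends to $\C[X_1,X_2,\dots]$, whose homology is $\operatorname{Tor}^Q(C,\C)$. There $y$ is a cycle for reasons of degree. Since $\theta^n(y^n)=n!$, no power of $y$ is a boundary. This contradicts Hilbert's syzygy theorem.
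\end{proof}

We now \emph{prove Theorem~\ref{unobs}}, beginning with $T^2_\nu=0$. Unless stated otherwise $F=\Delta^+$, and we use Lemma~\ref{localize}(a),(c) without comment. If $|\nu|\ge3$, then $T^1_\nu=T^2_\nu=0$ by Lemma~\ref{koszul}. So we assume $|\nu|\le2$.

We first make a computation. Let $\sigma\in\Sigma_0$, and suppose that $F=\Delta(\sigma)$ is contained in $\Delta^+$. Then $J=I\cup\supp\sigma$, with $I\perp\supp\sigma$, and $\Spec C$ is a nondegenerate quadric cone in $\C^3$ or $\C^4$. It has no vector fields of negative degree, $T^2(C)=0$, and $T^1(C)$ is spanned by the deformation which adds a constant to the equation. Therefore $H^n(K_F)=0$ unless $\nu-\sigma\in\G_F^\times$, and in that case
\begin{equation}\label{quadric}
H^n(K_F)=\Hom_{\fl_J}\bigl(H_{n-1}(\fu_J^-),\C_{\sigma-\nu}\bigr).
\end{equation}
Suppose that this is nonzero for $n=2$. Then $\nu=\sigma+\beta$ with $\beta\in S\cap\G_F^\times$, and $F=\Delta^+$ because $|\nu|\le2$. Since $\beta\perp J$, we have $\la\nu,\beta^\vee\ra=2$, so some color $D$ of $\beta$ lies in $F$. But $\rho_D(\beta)>0$ by (D1), which contradicts $\beta\in\G_F^\times$. Hence
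\begin{equation}\label{quadric2}
H^2(K_{\Delta(\sigma)})=0 .
\end{equation}

\subsection*{Case: $J$ contains a root $\al$ of type (a)}
Then $\Delta^+=\Delta(\al)$, and \eqref{quadric2} applies.

\subsection*{Case: some $D\in\Delta^+$ is not a color of a root in $J$}
Then $B=B'[x]$ with $x=v_{\omega_D}$. Since $\rho_D(\nu)>0$, the only possible elements of degree $-\nu$ in $T^\bullet(B)$ are multiples of $\partial/\partial x$. They exist only if $\Delta^+=\{D\}$ and $\rho_D(\nu)=1$. Then $J=I$ and $T^n_\nu=\Hom_\fl(H_n(\fu^-),\C_{-\nu})$. Moreover $\la\nu,\al^\vee\ra\le1$ for all $\al$. By Proposition~\ref{nakano}, $T^1_\nu=T^2_\nu=0$.

\subsection*{Case: every $D\in\Delta^+$ is the color of a root of type (b) or (2a)}
This is the remaining case, and it includes $\Delta^+=\emptyset$. We claim that $H^2(K_F)=0$ for some $F\subset\Delta^+$. If \eqref{ample} holds, take $F=\emptyset$. Otherwise \eqref{ample} fails for some $\al$. Then $\al$ has a color $D\in\Delta^+$, so it is not of type (a), and we take $F=\{D\}$. If $\al$ is in the support of an element of $\Sigma_0$, then \eqref{quadric2} applies. If not, then $\al$ is of type (b), $J=I\cup\{\al\}$, and
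\[
2\ge\rho_D(\nu)=\la\nu,\al^\vee\ra\ge\la\chi,\al^\vee\ra\ge2 .
\]
So $\al\perp I$ and $C=\C[x,y]$. As $\rho_D(\nu)=2$, all $T^i(B)_{-\nu}$ vanish. This proves the claim.

If $\nu$ is a multiple of a simple root, then \eqref{ample} fails for that root, and $F=\Delta^+$. Otherwise Lemma~\ref{localize}(b) applies. In both cases $T^2_\nu=0$.

\medskip
It remains to compute $T^1_\nu$. Note that no element of $\Sigma_0\cup\Sigma_1$ lies in $-\G$.

\subsection*{Case: $-\nu\in\G$}
Here $\Delta^+=\emptyset$ and \eqref{ample} holds. By Lemma~\ref{localize}(d), $T^1_\nu$ is the space of $\fl$-maps $c:\fu\otimes\fu\to\C_\nu$ with
\[
c([x,y],z)=c(x,[y,z])+c(y,[z,x]),
\]
modulo those of the form $\phi([x,y])$. Write $c=b+\omega$ with $b$ symmetric and $\omega$ skew. The equation says that $2b([x,y],z)$ is the cyclic sum of $c(x,[y,z])$. So it holds exactly when $b$ is invariant and $b([x,y],z)$ is the cyclic sum of $\omega([x,y],z)$; cf.\ \cite{Pi}. For invariant $b$, the form $b([x,y],z)$ is a $3$-cocycle. By Proposition~\ref{nakano}, $\C_\nu$ occurs neither in $H_3(\fu)$ nor in $H_2(\fu)$. Hence $\omega$ exists and is unique up to a coboundary, and $T^1_\nu\cong\cQ_\nu$.

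\subsection*{Case: $\supp\nu$ is of finite type}
If $\nu\in\Sigma_0$, then $\Delta^+=\Delta(\nu)$ by (D3), and $T^1_\nu=\C$ by \eqref{quadric}. If $\nu$ is a simple root of type (b), then $C=\C[x,y]$ and $T^1_\nu=0$ as above. So let $\nu\notin S\cup\Sigma_0$.

A highest weight vector of weight $\sum\lambda_k-\nu$ in $\bigotimes V(\lambda_k)$ lies in $\bigotimes V_{\supp\nu}(\lambda_k)$. Hence $T^1_\nu$ does not change if we replace $\fg$ by the reductive algebra $\fl_{\supp\nu}$. It is then a weight space of the tangent space of the moduli scheme of \cite{AB}, which was computed in \cite[Theorem~3.1]{ACF}. For $\nu\in\Lambda\setminus S$, that theorem says that $\dim T^1_\nu\le1$, with equality exactly under the following two conditions.
\begin{enumerate}[(i)]
\item Either $\nu$ is as in the upper part of Table~\ref{tab}, or $\nu=2\al$ with $\al^\vee$ even on $\Lambda$, or $\nu=\al+\beta$ with $\al\perp\beta$ and $\al^\vee=\beta^\vee$ on $\Lambda$.
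\item Every extremal ray of the dual cone of $\G$ which is positive on $\nu$ is spanned by a simple coroot.
\end{enumerate}
Since the datum is free, the last two alternatives in (i) would put $\nu$ in $\Sigma_0$, and (i) and (ii) amount to $\nu\in\Sigma_1$.

\subsection*{Case: $-\nu\notin\G$ and $\supp\nu$ is not of finite type}
The center of $L_J$ acts on $T^1(B)_{-\nu}$ by $-\nu$, and $\nu\notin\Z J$. Therefore
\[
T^1_\nu=\bigoplus_{\beta\notin J}\Hom_{\fl_J}\bigl(V_J(-\beta),T^0(B)_{-\nu}\bigr).
\]
Suppose that this is nonzero. Then $\Delta^+=\{D\}$, $\rho_D(\nu)=1$, and $C$ has a nonzero derivation of degree $-1$. Its flow moves the vertex of $\Spec C$, so this cone is smooth and $L_J$ is transitive on the lines in $V_J(\omega_D)^*$. By the second case above, this module is not one-dimensional. So it is the standard module of a component $\{\al_1,\dots,\al_r\}$ of $J$ of type $\mathsf A_r$ or $\mathsf C_r$, numbered so that $J\setminus I=\{\al_1\}$, and $\rho_D=\al_1^\vee$. In this situation
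\[
T^0(B)_{-\nu}=V_J(\omega_D)^*\otimes\C_{\omega_D-\nu}=V_J(\vartheta-\nu),
\]
where $\vartheta$ is the highest root of the component. Hence $\nu=\vartheta+\beta$ and $T^1_\nu=\C$. The equations $\la\nu,\al_j^\vee\ra=\delta_{j1}$ put $\nu$ in one of the last two rows of Table~\ref{tab}, so $\nu\in\Sigma_1$.

Conversely, let $\nu\in\Sigma_1$ be in one of these rows. The only simple coroot which is positive on $\nu$ is $\al_1^\vee$, and its value is $1$. So $\Delta^+=\Delta(\al_1)$ and $J=I\cup\{\al_1\}$. Since $I\perp\nu$, the set $\{\al_1,\dots,\al_r\}$ is a component of $J$, and we are in the situation just described. This completes the proof of Theorem~\ref{unobs}.\qed

\begin{cor}\label{laws}
There is a $\Tad$-equivariant bijection $m\mapsto(t_\nu)$ from the set of laws to $\prod_\nu T^1_\nu$. The root monoid of $m$ is generated by the $\nu$ with $t_\nu\ne0$.
\end{cor}

\begin{proof}
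For each $\nu$ choose a linear projection from the symmetric equivariant bilinear maps of degree $-\nu$ onto $T^1_\nu$, and let $t_\nu$ be the image of $m_\nu$. Associativity in degree $-\nu$ says that the coboundary of $m_\nu$ equals a finite sum of terms which are bilinear in $m_\eta$ and $m_{\nu-\eta}$, with $\eta\ne0,\nu$. If associativity holds in the degrees of smaller height, this sum is a Harrison cocycle. Since $T^2_\nu=0$, there is exactly one solution $m_\nu$ with given $t_\nu$. The bijection follows by induction on the height. The same induction shows that $m_\nu=0$ unless $\nu$ is a sum of weights $\eta$ with $t_\eta\ne0$.
\end{proof}

By \eqref{quadric}, for $\sigma\in\Sigma_0$ we have $t_\sigma\ne0$ exactly when the equation of the quadric fails to hold for the product $m$.

\section{Proof of Theorem~\ref{main}}\label{s5}

Let $R$ be any spherical algebra, with $\Lambda=\Z\G$ and $I=\G^\perp$. Normalize the $v_\lambda$ so that $v_\lambda v_\mu=v_{\lambda+\mu}$, and extend this notation to $\lambda\in\Lambda$. Let $p=v_{\lambda_0}$ with $\lambda_0\in\G$ in the relative interior of $\R_{\ge0}\G$. By Lemma~\ref{lst}, $A=R[p^{-1}]$ is a polynomial ring over $A^{\fn}=\C[\Lambda]$. For $\al\notin I$, the element $\xi_\al=f_\al p/p$ is one of the variables, and $R_{\{\al\}}[p^{-1}]=\C[\Lambda][\xi_\al]$.

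\subsection*{The datum of $R$}
A \emph{divisor} of $R$ is a prime ideal $D\ni p$ such that the local ring $R_D$ is a discrete valuation ring. Put $\rho_D(\lambda)=\ord_Dv_\lambda$. A derivation of $R_D$ which preserves $pR_D$ preserves the maximal ideal. So $D$ is stable under $\ft$, $\fn$ and the $f_\al$ with $\al\in I$. Let $\Delta(\al)$ be the set of divisors which are not stable under $f_\al$.

Let $\al\notin I$, and let $n_\al=\exp(e_\al)\exp(-f_\al)\exp(e_\al)$, an automorphism of $R$. If $D\in\Delta(\al)$ and $k=\ord_Dp$, then $f_\al^kp\notin D$. As $D$ is stable under $e_\al$, it follows that $n_\al p\notin D$. The converse is clear. So $\Delta(\al)$ corresponds to the set of prime factors of $p$ in the factorial ring $n_\al A$. This ring is a polynomial ring over $R_{\{\al\}}[(n_\al p)^{-1}]$. Hence $\Delta(\al)$, with the $\rho_D$, is identified with the set of colors of the spherical $L_{\{\al\}}$-variety $X_\al=\Spec R_{\{\al\}}$.

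We use the following facts about groups of semisimple rank one \cite{Lu1}, \cite[\S30]{Ti}. The variety $X_\al$ has no spherical root, the spherical root $2\al$, or the spherical root $\al$. Accordingly its colors are as in (b), (2a) or (a). Invariant valuations are nonpositive on the spherical root. For a color $D$, the canonical section of the linearized bundle $\mathcal O(D)$ on the open orbit is a highest weight vector on which $\al^\vee$ acts by $a_{D\al}$. In particular, (D1) holds.

Consider an extremal ray of the dual cone of $\G$ which contains no color, with primitive generator $\rho$. Choose $\lambda_1\in\G$ in the relative interior of the corresponding facet. All colors are positive on $\lambda_1$, so $\lambda_1^\perp=I$. By Lemma~\ref{lst}, $R[v_{\lambda_1}^{-1}]$ is a polynomial ring over $\C[\{\lambda\in\Lambda:\rho(\lambda)\ge0\}]$. The unique prime factor of $p$ in this ring gives a divisor $D$ with $\rho_D=\rho$. We let $\Delta$ consist of these divisors and of the colors. The conditions for being affine with weight monoid $\G$ then hold by construction.

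Next let $\al\ne\beta$ be of type (b), and put $j=-\la\al,\beta^\vee\ra$ and $j'=-\la\beta,\al^\vee\ra$. We have $e_\beta f_\beta\xi_\al=j\xi_\al$, and the other $e_\gamma$ kill $f_\beta\xi_\al$. Suppose $\Delta(\al)=\Delta(\beta)=\{D\}$. Let $w$ be a uniformizer of $R_D$, let $k=\ord_Dp=e_\al\xi_\al=e_\beta\xi_\beta$, and let $u$ be the unit $(f_\al w)(f_\beta w)$. The leading terms of $f_\beta\xi_\al$, $f_\al\xi_\beta$ and $\xi_\al\xi_\beta$ along $D$ are $-ku/w^2$, $-ku/w^2$ and $k^2u/w^2$. If $j>0$, then
\[
j^{-1}f_\beta\xi_\al+j'^{-1}f_\al\xi_\beta-k^{-1}\xi_\al\xi_\beta
\]
is $\fn$-invariant of weight $-\al-\beta$ and has a double pole. This gives $2=\rho_D(\al+\beta)=2-j'$, which is absurd. So $j=0$, and $f_\beta\xi_\al$ is a nonzero multiple of $v_{-\al-\beta}$. This proves (D2).

Conversely, suppose $j=0$ and $f_\beta\xi_\al\ne0$. Then $f_\beta\xi_\al$ has a double pole along the color of $\al$, while $\xi_\al$ has a simple one, so this color is not stable under $f_\beta$. Thus, for orthogonal roots of type (b),
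\begin{equation}\label{share}
\Delta(\al)=\Delta(\beta)\iff f_\beta\xi_\al\ne0 .
\end{equation}

If $D\notin\Delta(\al)$, then $\ord_D$ restricts to an invariant valuation of $X_\al$. Moreover $\xi_\al\in R_D$, and hence $f_\beta\xi_\al\in R_D$. This gives (D3) and proves part (a) of the theorem.

\subsection*{The Cox ring}
Given any divisor datum, let $\tilde\fg=\fg\oplus\C^\Delta$, with weight lattice $P\oplus\Z\Delta$, and put
\begin{equation}\label{free}
\omega_D=\sum_\al a_{D\al}\varpi_\al+D,\qquad\tilde\Lambda=\Lambda\oplus\bigoplus_D\Z\omega_D,\qquad\rho_{D'}(\omega_D)=\delta_{DD'} .
\end{equation}
This is a free datum for $\tilde\fg$; let $\tilde\G$ be its weight monoid. As $\tilde\Lambda\cap P=\Lambda$, the sets $\Sigma_0$, $\Sigma_1$ and $\N S\cap(-\G)$ are unchanged.

We return to $R$. For $D\in\Delta(\al)$ let $g_{D\al}=f_\al s/s$, where $s$ is the canonical section of $\mathcal O(D)$ on the open orbit of $X_\al$. For $D\notin\Delta(\al)$ let $g_{D\al}=0$. This element of $\C[\Lambda][\xi_\al]$ has weight $-\al$, and $e_\beta g_{D\al}=\delta_{\al\beta}a_{D\al}$. In type (a) it is therefore a linear combination of $\xi_\al$ and $v_{-\al}$. In the other types it is a multiple of $\xi_\al$, because $\xi_\al=\sum_D\rho_D(\lambda_0)g_{D\al}$.

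Let $\tilde A=A[s_D^{\pm1}:D\in\Delta]$, where $s_D$ is a variable of weight $\omega_D$. Extend the derivations $e_\al,f_\al$ by $e_\al s_D=0$ and $f_\al s_D=g_{D\al}s_D$. All Chevalley--Serre relations then hold, except possibly the Serre relations among the $f_\al$.

Let $D'\in\Delta$, with uniformizer $w$. We claim that
\[
g_{D\al}-\delta_{DD'}\,f_\al w/w\in R_{D'} .
\]
For $D'\in\Delta(\al)$ this follows from the definition of $g_{D\al}$. For $D'\notin\Delta(\al)$, the elements $f_\al w/w$ and $\xi_\al$ lie in $R_{D'}$, and in type (a) so does $v_{-\al}$, by (D3). Hence the ring
\[
\mathcal O_{D'}=\bigoplus_{E\in\Z\Delta}R_{D'}\,w^{-E_{D'}}s^E
\]
is stable under all $e_\al$ and $f_\al$.

Now let $y=(\operatorname{ad}f_\al)^{1-\la\beta,\al^\vee\ra}f_\beta$, of weight $-\eta$. This derivation kills $A$ and commutes with all $e_\gamma$. So $ys_D/s_D\in A^\fn$. By the stability of $\mathcal O_{D'}$, it also lies in every $R_{D'}$. If it were nonzero, we would have $-\eta\in\G$, whereas $\la\eta,\al^\vee\ra>0$. Thus $y=0$, and $\tilde\fg$ acts on $\tilde A$ by the Gabber--Kac theorem \cite[Theorem~9.11]{Ka}.

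The \textbf{Cox ring} $\tilde R$ is the set of elements of $\tilde A\cap\bigcap_D\mathcal O_D$ on which every $f_\al$ acts nilpotently. It is a $\tilde\fg$-stable subalgebra. It is integrable and locally $\fn$-finite, so it is a direct sum of simple highest weight modules \cite[Theorem~10.7]{Ka}. The $\fn$-invariant weight vectors in $\tilde A\cap\bigcap_D\mathcal O_D$ are the multiples of the $v_\lambda s^E$ with $\rho_D(\lambda)+E_D\ge0$ for all $D$. Each $f_\al$ acts nilpotently on them. Indeed, $v_\lambda\prod_{D\in\Delta(\al)}s_D^{E_D}$ corresponds to a global section of a linearized bundle on the open orbit of $X_\al$, and $f_\al$ kills the other $s_D$. So $\tilde R$ is a spherical algebra with weight monoid $\tilde\G$. Its part of degree $0\in\Z\Delta$ is $R$.

\subsection*{Which laws are Cox rings}
Fix an affine divisor datum. Let $\tilde R$ be given by a law for $\tilde\G$, with coordinates $(t_\nu)$, and let $R$ be its part of degree $0\in\Z\Delta$. Then $R$ is a spherical algebra with weight monoid $\G$. By Corollary~\ref{laws}, parts (b) and (c) of the theorem follow from the next lemma.

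\begin{lem}
The algebra $R$ has the given datum if and only if $t_\sigma\ne0$ for all $\sigma\in\Sigma_0$. In that case $\tilde R$ determines a marking of $R$ and is its Cox ring. If $\tilde R$ was constructed from a marked algebra, this is the original marking.
\end{lem}

\begin{proof}
Put $s_D=v_{\omega_D}$. Since $\rho_D(\lambda_0)>0$ for all $D$, Lemma~\ref{lst} gives $\tilde R[p^{-1}]=A[s_D^{\pm1}:D\in\Delta]$. Fix $\al\notin I$. For $D\in\Delta(\al)$, the element $\pi_D=n_\al^{-1}s_D/s_D$ is a polynomial in $\xi_\al$ over $\C[\Lambda]$, of degree $a_{D\al}$ and with constant leading coefficient. For $\lambda\in\G$ we have
\[
v_\lambda/n_\al v_\lambda=\prod_{D\in\Delta(\al)}(n_\al\pi_D)^{\rho_D(\lambda)} .
\]
So $\al$ has the prescribed type and colors for $R$ exactly when the $\pi_D$ are pairwise non-associated primes. In type (b) this always holds. In the other types we use the remark after Corollary~\ref{laws}; the following equations hold up to nonzero constants.

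In type (a), $s_{D'}f_\al s_D-s_Df_\al s_{D'}=t_\al v_{-\al}s_Ds_{D'}$. So $\pi_D$ and $\pi_{D'}$ are not associated exactly when $t_\al\ne0$. In type (2a), $2s_Df_\al^2s_D-(f_\al s_D)^2=t_{2\al}v_{-2\al}s_D^2$. So $\pi_D$ has discriminant $t_{2\al}v_{-2\al}$, and since $\al\notin\Lambda$ it is irreducible exactly when $t_{2\al}\ne0$.

Let $\al\perp\beta$ be of type (b). If they share the color $D$ in the datum, then $s_Df_\beta f_\al s_D-(f_\al s_D)(f_\beta s_D)=t_{\al+\beta}v_{-\al-\beta}s_D^2$, so $f_\beta\xi_\al=t_{\al+\beta}v_{-\al-\beta}$. If they do not, then $f_\beta\xi_\al=0$. By \eqref{share}, the colors of type (b) of $R$ coincide as prescribed exactly when all these $t_{\al+\beta}$ are nonzero.

Coincidences in type (a) are determined by the $\rho_D$ in any datum. Indeed, for $\beta$ of type (a) we have $D\in\Delta(\beta)$ if and only if $\rho_D(\beta)>0$. If $D$ is also a color of $\al\ne\beta$, then the two colors of $\beta$ take different values on $\al$. The non-colors are determined by $\G$ and the colors. This proves the first assertion, and the primes $n_\al\pi_D$ define the marking.

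Finally, $f_\al s_D/s_D=g_{D\al}$. In types (b) and (2a) both sides equal $\xi_\al/\rho_D(\lambda_0)$. In type (a) both are linear in $\xi_\al$ with the same leading coefficient, and both vanish along the $n_\al$-translate of $D$. So $\tilde R[p^{-1}]$ is the algebra $\tilde A$ above, and $\tilde R$ is the submodule generated by the $v_\lambda$ with $\lambda\in\tilde\G$. This gives the remaining assertions.
\end{proof}

\section{Loop groups and model spaces}\label{s6}

\emph{From now on $\fg$ is affine of type $\mathsf X_n^{(r)}$ and $\pm\delta\in\G$.} For $k>0$ divisible by $r$, let $\theta_k=z^{k+1}d/dz$. It is a derivation of $[\fg,\fg]$ of weight $k\delta$. It acts on each Verma module by $\theta_kv_\lambda=0$. It kills the vectors $f_\al^Nv_\lambda$ for reasons of weight, so it acts on $V(\lambda)$.

Multiplication by $q$ is the same for all laws. The operators $\varphi=\exp(\sum_kc_kq^k\theta_k)$ form a group, commute with $\ft$, and conjugate each $y\in[\fg,\fg]$ to a locally finite sum $\sum q^jy_j$ with $y_j\in[\fg,\fg]$. Such a sum is a derivation for every law $m$. Hence $\varphi m:=\varphi\circ m\circ(\varphi^{-1}\otimes\varphi^{-1})$ is again a law. This is what we mean by a \textbf{coordinate change}. We apply it to an algebra and its Cox ring together. It does not alter the $t_\sigma$ with $\sigma\in\Sigma_0$.

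\begin{proof}[Proof of Corollary~\ref{loop}]
By Section~\ref{s5} we may assume that the datum is free. We have $\N S\cap(-\G)=\N\delta$. Fix $\beta\notin I$. The radical of a form $b\in\cQ_{k\delta}$ is an ideal of $\fn$. If it contains $e_\beta$, then it contains every root space whose root involves $\beta$, and so $b=0$. Hence $\dim\cQ_{k\delta}\le\dim\fu_{k\delta-\beta}\le1$. If $\beta$ is long and $r\nmid k$, then $k\delta-\beta$ is not a root \cite[Proposition~6.3]{Ka}. This proves the claim about $\Sigma_2$.

Let $r\mid k$, and assume that $k\delta-\beta$ is a root of $\fu$. We show that $\theta_k$ is not a derivation for $m_0$. Suppose it is, and let $\pi:R\to\C[\Lambda]$ be as in Section~\ref{s4}. By \eqref{cot}, there is $y\in\fg_{k\delta}$ such that $\theta=\theta_k-y$ satisfies $\pi\theta=0$. For $a\in\fu^-$ we also have $\pi a=0$. Hence $\pi[\theta,a]=0$, so $[\theta,a]\in\fl\oplus\fu^-$. For $a,a'\in\fu^-$ this gives
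\[
0=([\theta,a],a')+(a,[\theta,a'])=-k\,(z^ka,a').
\]
This is false for $a=f_\beta$ and $a'=z^{-k}e_\beta$.

So the coboundary of $q^k\theta_k$ spans $T^1_{k\delta}$. If $c_k$ is the first nonzero coefficient of $\varphi$, then $\varphi$ fixes $t_{j\delta}$ for $j<k$ and adds a fixed nonzero multiple of $c_k$ to $t_{k\delta}$. By induction on $k$, every law can be moved by a unique coordinate change to a law with $t_{k\delta}=0$ for all $k$ divisible by $r$. The torus $\Tad$ preserves this condition and normalizes the coordinate changes. Now apply Theorem~\ref{main}.

The assumption on $k\delta-\beta$ fails only if $k=r=1$ and $I=S\setminus\{\beta\}$. Then $\cQ_\delta=0$ and all $\Sigma_i$ are empty. The same induction shows that there is a single class, as claimed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{model}]
Define a datum on $\Lambda$ without shared colors and without non-colors, as follows. If $\al^\vee$ is even on $\Lambda$ and $2\al\in\Lambda$, then $\al$ has type (a) or (2a), according as $\al\in\Lambda$ or not, and its colors have $\rho_D=\frac12\al^\vee$. All other roots have type (b). This is an affine divisor datum with weight monoid $\Lambda\cap P_+$ and $I=\emptyset$. The set $\Sigma_1$ consists of the sums of two adjacent simple roots which lie in $\Lambda$, except in type $\mathsf A_1^{(1)}$, where it is empty. Indeed, a simple coroot which is positive on such a sum has the value $1$ on it, and so belongs to a root of type (b). Let $R$ be any algebra with this datum and $t_\sigma\ne0$ for all $\sigma\in\Sigma_0\cup\Sigma_1$.

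Choose $k>0$ with $kP\subset\Lambda$, and put $p_i=v_{k\varpi_{\al_i}}$ and $J=S\setminus\{\al_i\}$. By Lemma~\ref{lst}, the open subset $p_i\ne0$ of $\Proj R/(q-1)$ is $\mathbb A^\infty\times Z_i'$, where $\C[Z_i']$ is the level zero part of $R_J[p_i^{-1}]/(q-1)$. The translates of $p_i$ span $V(k\varpi_{\al_i})$. The radical of the ideal generated by all these modules is a submodule which contains every $v_\lambda$ of positive level. So the translates of our open subsets cover $\Proj R/(q-1)$.

The affine spherical variety $Z_i'$ has the weight monoid of $Z_i$. By Losev's theorem \cite[Theorem~1.2]{Lo2}, an affine spherical variety is determined by its weight monoid and its valuation cone, so it remains to compare valuation cones. The valuation cone of an affine spherical variety consists of the functionals which are nonpositive on the root monoid, and it maps onto the valuation cone of any spherical quotient \cite{Kn1}. By Theorem~\ref{main}(c), the root monoid of $\tilde R_J$ is generated by $\Sigma^J=(\Sigma_0\cup\Sigma_1)\cap\N J$. We obtain $\C[Z_i']$ from $\tilde R_J$ by inverting $p_i$, taking invariants under a central torus, and setting $q=1$. The last step does not change the root monoid, since $\Z J\cap\Z\delta=0$. So the valuation cone of $Z_i'$ is cut out by $\Sigma^J$.

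The variety $Z_i$ is smooth, and its weight monoid consists of all dominant weights in $\Lambda_M$. By \cite{PeV}, see \cite[\S3]{PV}, its valuation cone is therefore cut out by the N-spherical roots of $\Lambda_M$. These are the sums of two adjacent roots of $J$ which lie in $\Lambda_M$, and the $2\al\in\Lambda_M$ with $\al\in J$ and $\al^\vee$ even on $\Lambda_M$. Up to positive factors, this set is $\Sigma^J$. Hence $Z_i'\cong Z_i$.
\end{proof}

\begin{rem}
\begin{enumerate}[(a),wide]
\item Let $K=\mathrm{SU}(n)$ or $\mathrm{Sp}(2n)$, with $\tau$ trivial. There is a model space with $\Lambda_M=\Lambda_\tau$ \cite{Kn3,PV}, and we may take $\Lambda=P$. We obtain a smooth projective model variety of the loop group: its homogeneous coordinate ring contains every integrable highest weight module exactly once. Model varieties of semisimple groups were classified in \cite{Lu3}.
\item For $K=\mathrm{SU}(2n)$ with $n\ge2$ and $\Lambda=P$, the set $\Sigma_1$ consists of the $\sigma_i=\al_i+\al_{i+1}$ with $i\in\Z/2n$. They satisfy $\sum_i(-1)^i\sigma_i=0$. By Corollary~\ref{loop}, the number $\prod_it_{\sigma_i}^{(-1)^i}\in\C^\times$ is an invariant, even up to coordinate changes. All its values give smooth model varieties with the same local models. So the uniqueness theorems of \cite{Lo1,Lo2} do not extend to loop groups, although Knop's uniqueness theorem for multiplicity free manifolds does.
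\end{enumerate}
\end{rem}

\end{document}
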